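\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{definition}[proposition]{Definition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{corank}{Corank One Property}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\e}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ov}{\overline}
\newcommand{\step}[1]{\par\medskip\noindent$#1.-$\ }

\begin{document}
\title[$p$-adic Fatou sets in higher dimension.]{On the structure of $p$-adic Fatou sets in higher dimension.}
\author{Claude}
\date{Autonomous unpublished manuscript}

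\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction.}
Let $p$ be a prime number and $\C_p$ the field of $p$-adic complex numbers.
By $\PP^k$ and $\Aff^k$ we mean the projective and affine spaces over $\C_p$ in the sense of Berkovich.

A theorem of J.~Rivera-Letelier says that a periodic Fatou component of a rational function in $\C_p(z)$ is either an immediate attracting basin or a component of the domain of quasi-periodicity \cite[Th\'eor\`eme~A]{RL}.
Thus, in one variable, the orbits in a periodic component never tend to its boundary.
This theorem has since been extended to other non-archimedean fields \cite[Theorem~9.14]{Be19} and to twisted maps of the line \cite{Bi}, \cite{NZ}.
These results depend on the fact that the Berkovich line is a tree.

In this paper we classify the periodic Fatou components of the endomorphisms of $\PP^2$ (Theorem~A).
Three of the four types are the expected ones.
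In the fourth, the orbits tend to the boundary, and they approach and leave a saddle point infinitely often.
We show that this type occurs (Theorem~B), but never for a polynomial map (Theorem~C).
The main step of the proof holds in every dimension, and in dimension one it gives back Rivera-Letelier's alternative.

\subsection{Components of the Fatou set.}
Throughout the paper, $f : M \to M$ is either an endomorphism of $M = \PP^k$ of degree at least two, or a dominant polynomial map of $M = \Aff^k$.
Uniform convergence refers to the usual distance $\Delta$ on $M$; see Section~\ref{preliminaries}.

\begin{definition}
The {\bf Fatou set} $F(f)$ is the set of points of $M$ having a neighborhood on which every sequence of iterates of $f$ has a uniformly convergent subsequence.
A connected component $\Omega$ is {\bf invariant} if $f(\Omega) \subset \Omega$, and {\bf periodic} if it is invariant under an iterate of $f$.
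\end{definition}

Another natural set is the set $F_b(f)$ of points near which the iterates are bounded, in the sense of Section~\ref{balls}.
Every component of $F(f)$ is a component of $F_b(f)$, and {\it the two sets are equal when the coefficients of $f$ are algebraic over $\Q_p$} (Proposition~\ref{fatou}).
For $M = \PP^1$ the set $F_b(f)$ is the usual Fatou set in the Berkovich line, and it has the same periodic components as $F(f)$ (Proposition~\ref{automatic}).
For other notions of normality and of Fatou set, see \cite{KS}, \cite{FKT}, \cite{RV} and Remark~\ref{green}.

Let $\Omega$ be an invariant component of $F(f)$.
A {\it limit map} is a locally uniform limit $h : \Omega \to M$ of iterates $f^{n_j}$, with $n_j \to \infty$.
The limit maps form a compact space $\Gamma$, of which $h \mapsto f \circ h$ is a homeomorphism (Lemma~\ref{shift}).
We write $(h_n)_{n \in \Z}$ for the orbit of $h = h_0$ under this homeomorphism.
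The component $\Omega$ is {\it recurrent} if some limit map takes a value in $\Omega$.
Otherwise all the limit maps take their values in $\partial\Omega$, and $\Omega$ contains no periodic point.

\begin{definition}
Let $S$ be a closed, connected and smooth analytic subspace of $\Omega$.
We say that $\Omega$ {\bf retracts onto} $S$ if $f$ induces an automorphism of $S$, the sequence $f^{n!}$ converges to a retraction $\pi : \Omega \to S$, and $\Delta(f^n, f^n \circ \pi) \to 0$, both limits being locally uniform on $\Omega$.
\end{definition}

\subsection{Classification of periodic components.}
A fixed point in dimension two is a {\it saddle} if its eigenvalues satisfy $|\lambda| < 1 < |\mu|$.

\begin{thmA}[Classification of Periodic Components]
Let $f$ be an endomorphism of $\PP^2$ over $\C_p$ of degree at least two, and let $\Omega$ be a periodic component of $F(f)$.
Replace $f$ by an iterate, so that $\Omega$ is invariant.
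Then exactly one of the following holds.
\begin{enumerate}
\item[1.] $\Omega$ is the immediate basin of an attracting fixed point.
\item[2.] $\Omega$ retracts onto a curve.
\item[3.] $\Omega$ is {\bf quasi-periodic}: $f$ is an automorphism of $\Omega$ and $f^{n!} \to \id$.
\item[4.] $\Omega$ is {\bf oscillating}: it is not recurrent, and
\begin{enumerate}
\item[(a)] the constant limit maps form a finite non-empty set $\Sigma \subset \partial\Omega$ of saddle fixed points;
\item[(b)] for every limit map $h$, the sequence $(h_n)$ has an accumulation point in $\Sigma$ both as $n \to +\infty$ and as $n \to -\infty$;
\item[(c)] for every $P \in \Sigma$ there are non-constant limit maps $h^s$ and $h^u$ such that $h^s_n \to P$ and $h^u_{-n} \to P$ as $n \to +\infty$.
\end{enumerate}
\end{enumerate}
\end{thmA}

The component of the origin is of type 1, 2 and 3 for the maps $(x^d, y^d)$, $(x + x^d, y^d)$ and $(x + x^d, y + y^d)$, respectively.
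The next theorem shows that type~4 occurs too.
So the direct analogue of Rivera-Letelier's theorem is false in every dimension $k \ge 2$.

\begin{thmB}
For every prime $p$ and all integers $k \ge 2$ and $d \ge 3$, there is an endomorphism of $\PP^k$ of degree $d$, defined over $\Q$, with an invariant Fatou component that is not recurrent and whose limit maps all have rank at least $k - 2$.
For $k = 2$ this component is oscillating: its orbits tend to the triangle $xyz = 0$ and accumulate on the three vertices.
\end{thmB}

A {\it H\'enon map} is a composition of maps $(x, y) \mapsto (y, q(y) - ax)$, with $a \in \C_p^*$ and $q$ a polynomial of degree at least two.
Quadratic H\'enon maps over local fields are studied in \cite{ADP}.

\begin{thmC}
In each of the following situations, one of the cases 1, 2, 3 of Theorem~A holds for an iterate of $f$.
\begin{enumerate}
\item[(i)] $f$ is a dominant polynomial map of $\Aff^2$, and $\Omega$ is a periodic component of $F(f)$.
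\item[(ii)] $f$ is an endomorphism of $\PP^2$ extending a polynomial map, and $\Omega$ is a periodic component of $F(f)$.
\item[(iii)] $f$ is a H\'enon map, and $\Omega$ is a periodic component of the interior of the set of points with bounded forward orbit.
\end{enumerate}
\end{thmC}

Over $\C$, the recurrent components in dimension two were described by Bedford and Smillie \cite{BS}, Forn{\ae}ss and Sibony \cite{FS} and Ueda \cite{Ue}.
Lyubich and Peters \cite{LP} treated the non-recurrent ones, assuming that the limit set is unique for endomorphisms, and that the Jacobian is small for H\'enon maps.
Theorems~A and~C need no hypothesis of either kind.

We leave three questions open.
We do not know whether oscillating components exist in degree two, nor whether their limit maps always form a finite network of saddle connections.
When the coefficients are transcendental over $\Q_p$, we do not know whether $F_b(f)$ can have a periodic component outside $F(f)$, except for $k = 1$ and for H\'enon maps.

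\subsection{A corank one property for limit maps.}
The proof in \cite{RL} rests on a fixed point property on a tree.
We use the following statement instead.
The {\it rank} of an analytic map is the generic rank of its derivative.

\begin{corank}
Let $k \ge 1$ and let $\Omega$ be an invariant component of $F(f)$.
Suppose that there is a non-empty closed set $Z \subset \Gamma$, stable under $h \mapsto f \circ h$, all of whose elements have rank at least $k - 1$.
Then $\Omega$ retracts onto a subspace of dimension $k - 1$ or $k$.
\end{corank}

For $k = 1$ the hypothesis always holds, and the conclusion is the alternative of \cite{RL}.
By Theorem~B, {\it the bound $k - 1$ is optimal for every $k \ge 2$}.

The idea is that $f$ moves the image of a limit map inside itself, as a flow does with its trajectories.
When these images have codimension one, a single cocycle, the Jacobian, governs the transverse direction.
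The argument is then in the spirit of Schwartz's generalization of the Poincar\'e--Bendixson theorem \cite{Sc}.
As in Benedetto's work \cite{Be00}, it uses that an ultrametric map has no distortion away from its critical points.
Our treatment of recurrent components follows the pattern of the complex case.

\section{Preliminaries.}\label{preliminaries}
We normalize $|p| = 1/p$ and write $\|\cdot\|$ for the maximum norm of vectors and matrices.
We refer to \cite{Ber90} for analytic spaces.

\subsection{Balls and polydiscs.}\label{balls}
Let $L$ be a complete valued extension of $\C_p$.
On $\PP^k(L)$ and $\Aff^k(L)$ we use the ultrametric distances
$$
\Delta(z, w) = \frac{\max_{i,j} |z_i w_j - z_j w_i|}{\|z\| \, \|w\|}
\quad \mbox{and} \quad
\Delta(z, w) = \min\{1, \|z - w\|\}.
$$
A point $\xi \in M$ is regarded as a point with coordinates in its completed residue field.
It is {\it classical} if this field is $\C_p$; classical points are dense.
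For analytic maps $g$ and $h$ the function $\xi \mapsto \Delta(g(\xi), h(\xi))$ is thus defined, and it is continuous.
Its supremum on a set $V$ is denoted $\Delta_V(g, h)$.

A ball of $\PP^k(L)$ of radius less than one lies in a standard chart $\{|z_i| = \|z\|\}$, where $\Delta$ is given by the maximum norm.
We use these charts to subtract nearby points and to compute derivatives.
The norms of the results do not depend on the charts.
Unless a field is specified, a {\it ball} is a closed ball of $M$ with classical center and with radius in $|\C_p^*| \cap (0, 1)$.

A {\it polydisc} is the image of the closed unit polydisc under a projective transformation (an affine one if $M = \Aff^k$).
On a polydisc, $\Delta$ is bi-Lipschitz equivalent to the distance given by its coordinates.
For some $\e > 0$, a polydisc contains every point within distance $\e$ of one of its points.

A family of analytic maps with values in $M$ is {\it bounded} on $V$ if there are finitely many polydiscs such that each member of the family sends $V$ into one of them.
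Suppose that a family is locally bounded on an open set $U \subset M$.
By the Cauchy estimates, it is uniformly Lipschitz on a ball of $M(L)$ around any given point of $U(L)$.
In particular its derivatives at that point are bounded.
Likewise, locally uniform convergence implies convergence of the derivatives at each point.

\subsection{Affinoids and generic points.}
By {\it affinoid} we mean a strictly affinoid domain of $M$.
The absolute value of an analytic function on an affinoid attains its maximum on a finite set independent of the function, the Shilov boundary.
For a ball this set is reduced to the Gauss point.

We call a point {\it generic} if it is in the Shilov boundary of some affinoid.
The residue field of its completed residue field then has transcendence degree $k$ over $\ov{\mathbb F}_p$.
So a proper closed analytic subset of a connected open set contains no generic point.

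\subsection{Local estimates.}
Put $J_n(z) = |\det Df^n(z)|$ and $J = J_1$.
As the characteristic is zero, $J_n$ does not vanish identically.
Hence it vanishes at no generic point, and the image of a ball under $f^n$ contains a ball.

The map $f$ is Lipschitz.
So there is $r_0 \in |\C_p^*|$, with $r_0 \le |p|$, such that $f$ sends each ball of $M(L)$ of radius $r_0$ into a ball of radius $|p|$.
By the Cauchy estimates, there is $\Lambda \ge 1$ such that for $\Delta(z, w) \le r_0$,
\begin{equation}\label{taylor}
\begin{gathered}
\|f(w) - f(z) - Df(z)(w - z)\| \le \Lambda \|w - z\|^2, \\
|\det Df(w) - \det Df(z)| \le \Lambda \|w - z\|.
\end{gathered}
\end{equation}
If $M = \Aff^k$, this holds on each bounded set.
Every argument below takes place in a fixed bounded set, and $r_0$ and $\Lambda$ are chosen accordingly.

\section{The Fatou set and its components.}
Since $f$ is Lipschitz on bounded sets, $F(f^n) = F(f)$ for all $n \ge 1$.
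Recall that $F_b(f)$ is the set of points having a neighborhood on which the family $\{f^n\}_{n \ge 0}$ is bounded.
If $f$ is open, as endomorphisms and H\'enon maps are, then it sends $F_b(f)$ into itself.

\begin{proposition}\label{fatou} \
\begin{enumerate}
\item $F(f) \subset F_b(f)$, with equality if the coefficients of $f$ are algebraic over $\Q_p$.
\item Let $\Omega$ be a component of $F_b(f)$.
If $\{f^n\}$ is totally bounded for $\Delta_B$ for some ball $B \subset \Omega$, then $\Omega \subset F(f)$.
\end{enumerate}
In particular every component $\Omega$ of $F(f)$ is a component of $F_b(f)$, and so $\ov\Omega \cap F_b(f) = \Omega$.
\end{proposition}

The proof uses the following form of Vitali's theorem, which in turn depends on Lemma~\ref{restriction} in the Appendix.

\begin{lemma}\label{vitali}
Let $(g_n)$ and $(g_n')$ be locally bounded sequences of analytic maps from a connected open set $U \subset M$ to $M$.
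If $\Delta_B(g_n, g_n') \to 0$ for some ball $B \subset U$, then $\Delta(g_n, g_n') \to 0$ locally uniformly on $U$.
\end{lemma}
\begin{proof}
The set $U_0$ of points near which the convergence is uniform is open and non-empty.
Let $\xi \in U$ be in its closure.
Take neighborhoods $V \subset V'$ of $\xi$ as in Lemma~\ref{restriction}, with both sequences bounded on $V'$.
Then $V$ contains a ball on which the convergence is uniform.

If $M = \PP^k$, the maps $g_n$ and $g_n'$ have homogeneous coordinates on $V'$ whose norms are bounded above and below independently of $n$.
So $\Delta(g_n, g_n')$ is comparable to the largest of the $2 \times 2$ minors of these coordinates.
The minors are bounded on $V'$ and tend to zero on a ball of $V$.
By Lemma~\ref{restriction} they tend to zero on $V$.
If $M = \Aff^k$, we argue in the same way with $g_n - g_n'$.
Thus $\xi \in U_0$, and $U_0 = U$.
\end{proof}

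\begin{proof}[Proof of Proposition~\ref{fatou}]
\step{1} Near a point of $F(f)$, every iterate is within distance $|p|^2$ of one of finitely many iterates.
If $M = \Aff^k$, it follows that the iterates are bounded near this point.
If $M = \PP^k$, shrink the neighborhood so that each of these finitely many maps sends it into a polydisc $\{|z_i| \ge |p| \, \|z\|\}$.
Then every iterate does so.

Suppose that $f$ is defined over a finite extension $K$ of $\Q_p$, and that the iterates are bounded near $\xi$.
After enlarging $K$, the finitely many polydiscs involved have coordinates defined over $K$.
Part 1 of Lemma~\ref{restriction} then shows that $\xi \in F(f)$.

\step{2} Every sequence of iterates has a subsequence which is Cauchy for $\Delta_B$.
By Lemma~\ref{vitali} this subsequence is uniformly Cauchy on each compact subset of $\Omega$, so it converges to an analytic map.
\end{proof}

\begin{remark}\label{green}
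Let $f$ be an endomorphism of degree $d$ with algebraic coefficients, $\hat f$ a lift, and $G = \lim d^{-n} \log \|\hat f^n\|$ the Green function, read in an affine chart.
Then $F(f)$ contains every point near which $G$ is a real linear combination of $1$ and of finitely many functions $\log|u_i|$, with $u_i$ analytic and invertible.
Indeed, the $u_i$ can be taken over a finite extension of $\Q_p$.
As $\log\|\hat f^n\| - d^n G$ is bounded, dividing $\hat f^n$ by a suitable monomial in $p$ and the $u_i$ gives lifts bounded above and below, and Lemma~\ref{restriction} applies.
\end{remark}

\subsection{Limit maps.}
Fix an invariant component $\Omega$ of $F(f)$, and put $\Gamma' = \Gamma \cup \{f^n|_\Omega \mid n \ge 0\}$.
This family is locally bounded.
Each of its elements commutes with $f$ and takes its values in $\ov\Omega$.

\begin{lemma}\label{shift}
For each ball $B \subset \Omega$, the function $\Delta_B$ is a distance on $\Gamma'$ that defines locally uniform convergence, and $\Gamma$ and $\Gamma'$ are compact.
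The map $g \mapsto f \circ g$ is continuous and injective on $\Gamma'$, and it is a homeomorphism of $\Gamma$.
\end{lemma}
\begin{proof}
The first assertion follows from Lemma~\ref{vitali} and the definition of $F(f)$.
If $f \circ g = f \circ g'$, then $g \circ f = g' \circ f$.
So $g$ and $g'$ agree on a ball contained in $f(\Omega)$, and $g = g'$.
Finally, if $h = \lim f^{n_j}$, then $h = f \circ g$ for any accumulation point $g$ of $(f^{n_j - 1})$.
\end{proof}

We write $\widehat\Z$ for the profinite completion of $\Z$.

\begin{lemma}\label{recurrent}
If $\Omega$ is recurrent, there is a continuous surjection $t \mapsto \pi_t$ from $\widehat\Z$ onto $\Gamma$ such that $f \circ \pi_t = \pi_{t + 1}$, and such that $\Delta(f^n, \pi_n) \to 0$ locally uniformly.
In particular $f^{n!} \to \pi_0$, and $\{h_n\}_{n \ge 0}$ is dense in $\Gamma$ for every $h \in \Gamma$.
\end{lemma}
\begin{proof}
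Let $h \in \Gamma$ take a value in $\Omega$.
The open set $h^{-1}(\Omega)$ contains a classical point.
So there are balls $B, B' \subset \Omega$ with $h(B) \subset B'$, such that all the iterates are $C$-Lipschitz on $B'$.

Given a small $\e > 0$, choose $a, b \ge 1$ such that $f^a$ and $f^{a + b}$ are within $\e / C$ of $h$ on $B$.
These two maps send $B$ into $B'$, so $\Delta_B(f^m, f^{m + b}) \le \e$ for all $m \ge a$.
By the ultrametric inequality,
$$
\Delta_B(f^m, f^{m'}) \le \e \quad \mbox{whenever } m, m' \ge a \mbox{ and } m \equiv m' \bmod b.
$$
Hence $f^m$ has a limit $\pi_t$ in $\Gamma'$ when $m$ tends to infinity in $\N$ and to $t$ in $\widehat\Z$.
Moreover $\Delta_B(f^m, \pi_t) \le \e$ if $m \ge a$ and $m \equiv t \bmod b$.
The assertions follow from this, Lemma~\ref{vitali}, and the density of $t + \N$ in the compact group $\widehat\Z$.
\end{proof}

\section{Stable orbits.}
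Fix an invariant component $\Omega$ of $F(f)$.
This section is devoted to the following criterion.
Here $\wedge^{k - 1}$ denotes the matrix of the minors of order $k - 1$, which is $1$ if $k = 1$.

\begin{proposition}\label{inside}
Let $h \in \Gamma$.
Suppose that at every generic point $\eta \in \Omega$,
$$
\inf_{n \ge 0} \|{\wedge^{k - 1}} Dh_n(\eta)\| > 0
\quad \mbox{and} \quad
\sup_{m, n \ge 0} J_m(h_n(\eta)) < \infty.
$$
Then $h(\Omega) \subset \Omega$.
\end{proposition}

We first prove two lemmas, which do not involve $\Omega$ and which will be used again later.

\begin{lemma}\label{shadow}
Let $(z_n)_{n \ge 0}$ be an orbit in $M(L)$ such that $\|Df^m(z_n)\| \le C$ for all $m, n \ge 0$, and let $\e \le \min\{r_0 / C, 1 / (\Lambda C^2)\}$.
If a finite or infinite sequence $(w_n)$ satisfies $\Delta(w_0, z_0) \le \e$ and $\Delta(w_{n + 1}, f(w_n)) \le \e$, then $\Delta(w_n, z_n) \le C\e$ for all $n$.
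\end{lemma}
\begin{proof}
Suppose that $e_j = w_j - z_j$ has norm at most $C\e$ for $j \le n$.
By (\ref{taylor}) we have $e_{j + 1} = Df(z_j) e_j + R_j$ for $j \le n$, with $\|R_j\| \le \max\{\e, \Lambda C^2 \e^2\} = \e$.
Therefore
$$
e_{n + 1} = Df^{n + 1}(z_0) e_0 + \sum_{j = 0}^n Df^{n - j}(z_{j + 1}) R_j
$$
has norm at most $C\e$.
\end{proof}

\begin{lemma}\label{triangular}
Let $(g_n)$ be a bounded sequence of analytic maps on a neighborhood of a point $\eta \in M$, indexed by $\N$ or by $\Z$, such that $g_{n + 1} = f \circ g_n$.
Put $z_n = g_n(\eta)$, and suppose that $\|{\wedge^{k - 1}} Dg_n(\eta)\| \ge c > 0$ for all $n$.
\begin{enumerate}
\item If $\sup_{m, n} J_m(z_n) < \infty$, then $\sup_{m, n} \|Df^m(z_n)\| < \infty$.
\item If $\inf_{m, n} J_m(z_n) > 0$, then $\sup_{m, n} \|Df^m(z_n)^{-1}\| < \infty$.
\item If $\inf_n J(z_n) > 0$ and $\sup_m J_m(z_0) < \infty$, then there is $\rho > 0$ such that every point $w$ with $\Delta(w, z_0) \le \rho$, over any field extension, satisfies $\Delta(f^n(w), z_n) \le r_0$ for all $n \ge 0$.
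\end{enumerate}
\end{lemma}
\begin{proof}
Adjoin to the field the entries of a $k \times (k - 1)$ matrix $v$ of indeterminates, with the Gauss norm.
The maximal minors of $v$ involve distinct monomials, so they are orthonormal.
By the Cauchy--Binet formula, $v_n = Dg_n(\eta) v$ has a maximal minor of absolute value at least $c$.
So there is a vector $\nu_n$ with $\|\nu_n\| \le 1/c$ and $\det(v_n, \nu_n) = 1$.
For $(t, s) \in \Aff^{k - 1} \times \Aff^1$ near the origin, put
$$
\Phi_n(t, s) = g_n(\eta + vt) + s \nu_n.
$$
These maps are defined and uniformly bounded on a fixed ball, and $\det D\Phi_n(0) = 1$.
By the inverse function theorem they are analytic charts at $z_n$, whose size and bi-Lipschitz constants can be taken independent of $n$.

The maps $\varphi_n = \Phi_{n + 1}^{-1} \circ f \circ \Phi_n$ are therefore defined and uniformly bounded on a fixed ball.
They satisfy $\varphi_n(t, 0) = (t, 0)$, so
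$$
\varphi_n(t, s) = (t + s \, b_n(t, s), \ s \, a_n(t, s)),
$$
where $a_n$ and $b_n$ are uniformly bounded and $|a_n(0)| = J(z_n)$.
In these charts, with $\alpha_j = a_n(0) \cdots a_{n + j - 1}(0)$, we have
$$
Df^m(z_n) =
\begin{pmatrix}
\id & \sum_{j = 0}^{m - 1} \alpha_j \, b_{n + j}(0) \\
0 & \alpha_m
\end{pmatrix}.
$$
Since $|\alpha_j| = J_j(z_n)$, this gives 1.
Under the hypothesis of 2 we have $|\alpha_j / \alpha_m| = 1 / J_{m - j}(z_{n + j})$, and inverting the matrix gives 2.

Under the hypothesis of 3, there is a fixed ball on which $|a_n|$ is identically equal to $J(z_n)$, for every $n$.
As long as the successive images $(t_n, s_n)$ of a point $(t_0, s_0)$ stay in this ball, we have
$$
|s_n| = J_n(z_0) |s_0| \quad \mbox{and} \quad \|t_n - t_0\| \le C \max_{j < n} |s_j|.
$$
So $\|(t_n, s_n)\| \le C' \|(t_0, s_0)\|$, with $C'$ independent of $n$.
If $(t_0, s_0)$ is small enough, this holds for all $n$ by induction, and 3 follows.
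\end{proof}

\begin{proof}[Proof of Proposition~\ref{inside}]
Let $\xi \in \Omega$, and let $V \subset \Omega$ be an affinoid neighborhood of $\xi$ on which $\Gamma$ is bounded.
Choose polydiscs $D_n \supset h_n(V)$ from a finite list.
In the coordinates of $D_n$ and $D_{n + m}$, the matrix $Df^m \circ h_n$ is analytic on $V$, and these coordinates change its norm by a bounded factor.
By part 1 of Lemma~\ref{triangular}, these matrices are bounded independently of $m$ and $n$ on the Shilov boundary of $V$, hence on $V$.

For $\e > 0$ consider the open subset
$$
W = \{(y, w) \mid y \in \mathrm{int}\, V, \ \Delta(h(y), w) < \e\}
$$
of the analytic space $M \times M$.
If $\e$ is small, Lemma~\ref{shadow} shows that $f^n(w) \in D_n$ for all $(y, w) \in W$ and $n \ge 0$.
The second projection $M \times M \to M$ is smooth, and smooth morphisms are open \cite[\S 3.7]{Ber93}.
So the projection of $W$ is a neighborhood of $h(\xi)$ on which the iterates are bounded.
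Thus $h(\xi) \in \ov\Omega \cap F_b(f) = \Omega$.
\end{proof}

\section{A corank one property for limit maps.}
In this section we prove the Corank One Property.
Fix $\Omega$ and $Z$ as in its statement.
Replacing $Z$ by the intersection of its forward images, we can suppose that $h \mapsto f \circ h$ is a bijection of $Z$.
At a generic point $\eta \in \Omega$, the derivative of a limit map has its generic rank.
Since $Z$ is compact, it follows that
\begin{equation}\label{rank}
\inf_{h \in Z} \|{\wedge^{k - 1}} Dh(\eta)\| > 0.
\end{equation}

\subsection{The component is recurrent.}
Let $B \subset \Omega$ be a ball so small that each element of $\Gamma'$ sends it into a ball of radius $r_0$.
Let $\eta$ be its Gauss point.

\step{1} Suppose that $J(h(\eta)) = 0$ for some $h \in Z$.
Then $J \circ h$ vanishes identically on $\Omega$, and so does $J \circ h_n = J \circ h \circ f^n$ for every $n \ge 0$.
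By (\ref{rank}) and Proposition~\ref{inside} we have $h(\Omega) \subset \Omega$.

By compactness, we can therefore suppose that there is $c \in (0, 1)$ such that $J(h(\eta)) \ge c$ for all $h \in Z$.

\step{2} Suppose that $\sup_m J_m(h(\eta)) < \infty$ for some $h \in Z$.
Let $\rho \le r_0$, with $\rho \in |\C_p^*|$, be given by part 3 of Lemma~\ref{triangular} for $g_n = h_n$.
We claim that for every $n \ge 0$,
$$
\Delta(f^n(h(y) + e), h_n(y)) \le r_0 \quad \mbox{for all } (y, e) \in B \times \{\|e\| \le \rho\}.
$$
This is clear for $n = 0$.
If it holds for $n$, then $f^{n + 1}(h(y) + e)$ stays in the ball of radius $|p|$ that contains $h_{n + 1}(B)$.
So $f^{n + 1}(h(y) + e) - h_{n + 1}(y)$ is a vector of analytic functions on $B \times \{\|e\| \le \rho\}$.
Its norm is largest at the Gauss point of this product.
That point lies over $\eta$, so the norm there is at most $r_0$ by the choice of $\rho$.
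This proves the claim.

For a classical point $y \in B$, the claim shows that $h(y) \in F_b(f)$.
As $h(y) \in \ov\Omega$, we get $h(y) \in \Omega$.

\step{3} In the remaining case, every $h \in Z$ satisfies $J_m(h(\eta)) > 1$ for some $m \ge 1$.
By compactness we can take $m \le N$, with $N$ independent of $h$.
Cutting an orbit into such blocks gives $J_m(h(\eta)) \ge c^N$ for all $m \ge 0$ and $h \in Z$.

Fix $h \in Z$ and put $z_j = h_j(\eta)$ for $j \in \Z$.
By part 2 of Lemma~\ref{triangular} there is $C \ge 1$ such that $\|Df^m(z_j)^{-1}\| \le C$ for all $m$ and $j$.
Choose $\delta_1 \in (0, r_0]$ with $C \Lambda \delta_1 < 1$.
By Lemma~\ref{shift} there is $\delta_2 \in (0, \delta_1]$ such that for $g, g' \in \Gamma'$,
\begin{equation}\label{backward}
\Delta_B(f \circ g, f \circ g') \le \delta_2 \quad \mbox{implies} \quad \Delta_B(g, g') \le \delta_1.
\end{equation}
Take $\e > 0$ such that $\Lambda C^4 \e \le 1$, and such that $C\e$ is smaller than $\delta_2$ and than the radius of $B$.
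Take $n$ with $\Delta_B(f^n, h) \le \e$.
We prove by induction that
\begin{equation}\label{past}
\Delta_B(f^{n - m}, h_{-m}) \le C\e \quad \mbox{for } 0 \le m \le n.
\end{equation}
When the left side is at most $r_0$, it is the norm of $e_m = f^{n - m}(\eta) - z_{-m}$, because $\eta$ is the Gauss point of $B$.

Suppose that (\ref{past}) holds up to some $m < n$.
By (\ref{backward}), the vector $e_{m + 1}$ is defined and has norm at most $\delta_1$.
For $j \le m$ write $e_j = Df(z_{-j - 1}) e_{j + 1} + R_j$, with $\|R_j\| \le \Lambda \|e_{j + 1}\|^2$.
Then
$$
\|e_{m + 1}\| \le \max\{C \|e_m\|, \ C \Lambda \delta_1 \|e_{m + 1}\|\},
$$
so $\|e_{m + 1}\| \le C^2 \e$.
It follows that $\|R_j\| \le \e$ for all $j \le m$.
Hence
$$
e_{m + 1} = Df^{m + 1}(z_{-m - 1})^{-1} e_0 - \sum_{j = 0}^m Df^{m + 1 - j}(z_{-m - 1})^{-1} R_j
$$
has norm at most $C\e$.
This proves (\ref{past}).
For $m = n$ it gives $h_{-n}(B) \subset B$.
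So $\Omega$ is recurrent in all three cases.

\subsection{The retraction.}
Let $(\pi_t)$ be given by Lemma~\ref{recurrent}.
Every forward orbit is dense in $\Gamma$, so $Z = \Gamma$.

\step{1} We show that $\pi_t(\Omega) \subset \Omega$ for all $t$.
Let $\eta \in \Omega$ be any generic point, and consider the continuous function $\chi(t) = J(\pi_t(\eta))$ on $\widehat\Z$.
By (\ref{rank}) and Proposition~\ref{inside}, it is enough to bound the products $\chi(t) \cdots \chi(t + m - 1)$ independently of $t$ and $m$.

If $\chi(t) = 0$ for some $t$, then $J \circ \pi_t \circ f^n$ vanishes identically for all $n \ge 0$.
So $\chi$ vanishes on $t + \N$, hence everywhere.

Otherwise $\chi$ is bounded below by a positive number.
By (\ref{taylor}) it is then locally constant, so it has a period $b \ge 1$.
For the same reason $J(f^n(\eta)) = \chi(n)$ for large $n$.
The sequence $J_n(\eta)$ is bounded and never vanishes, so $\chi(1) \cdots \chi(b) \le 1$.
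In both cases the products are bounded.

\step{2} We can now compose limit maps.
Letting $m$ tend to infinity in $\N$ and to $s$ in $\widehat\Z$ in the identity $f^m \circ \pi_t = \pi_{t + m}$, we get $\pi_s \circ \pi_t = \pi_{s + t}$.
So $\pi = \pi_0 = \lim f^{n!}$ is a retraction of $\Omega$ onto its fixed locus $S$, which is a closed and connected analytic subspace.
The map $f|_S = \pi_1|_S$ has inverse $\pi_{-1}|_S$, and $\Delta(f^n, f^n \circ \pi) = \Delta(f^n, \pi_n) \to 0$.

Smoothness follows from H.~Cartan's argument.
Take coordinates centered at a classical point of $S$, and let $E = D\pi(0)$.
The map $\phi = E\pi + (\id - E)(\id - \pi)$ is tangent to the identity and satisfies $\phi \circ \pi = E \phi$.
So $S$ is smooth at its classical points, hence smooth.
Its dimension is the rank of $\pi$, which is at least $k - 1$.
\qed

\section{Constant limits and saddles.}
In this section $k \le 2$, and $\Omega$ is an invariant component of $F_b(f)$.

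\begin{proposition}\label{constant}
Suppose that a sequence $f^{n_j}$, with $n_j \to \infty$, converges locally uniformly on $\Omega$ to a classical point $P$.
Then $P$ is fixed, and there are two cases.
\begin{enumerate}
\item $P$ is attracting, $\Omega$ is its immediate basin, and $f^n \to P$ locally uniformly on $\Omega$.
\item $M = \PP^2$ and $P$ is a saddle.
If moreover $\Omega \subset F(f)$, there are non-constant limit maps $h^s$ and $h^u$ such that $h^s_n \to P$ and $h^u_{-n} \to P$ as $n \to +\infty$.
\end{enumerate}
\end{proposition}

The first part of the proof is a version of the Butler--McGehee lemma \cite{FW}.
In the second part we exclude $M = \Aff^2$ by Liouville's theorem on the unstable curve.
It plays the role that Wiman's theorem has in \cite{LP}.

\subsection{Entrance and exit times.}\label{times}
\step{1} We have $f(P) = \lim f^{n_j} \circ f = P$.
We shall use the following observation several times.
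\begin{quote}
$(*)$ If $m_j \to \infty$ and $f^{m_j} \to P$ uniformly on a ball of $\Omega$, then $f^{m_j + i} \to P$ locally uniformly on $\Omega$, for every $i \in \Z$.
\end{quote}
For $i \ge 0$ this follows from Lemma~\ref{vitali}.
For $i < 0$ it follows from the same lemma, since the image of a ball under $f^{|i|}$ contains a ball.

Let $\lambda$ and $\mu$ be the eigenvalues of $A = Df(P)$, with $|\lambda| \le |\mu|$, and with $\lambda = \mu$ if $k = 1$.
If $|\mu| \le 1$, the powers of $A$ are bounded, by the Cayley--Hamilton theorem.
Then $P \in \ov\Omega \cap F_b(f) = \Omega$ by Lemma~\ref{shadow}.
It follows that $A^{n_j} \to 0$, so $P$ is attracting.
By Lemma~\ref{vitali}, $f^n \to P$ on $\Omega$.
As the basin of $P$ is contained in $F_b(f)$, we are in case 1.

\step{2} Suppose from now on that $|\mu| > 1$.
Take affine coordinates centered at $P$ in which $A$ is in Jordan form, so that $\|A\| = |\mu|$ and $\|Az\| \ge |\lambda| \, \|z\|$.
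Let $N = \{\|z\| \le r\}$, with $r$ small, and let $V \subset \Omega$ be any compact set containing a ball.

On $N$, the matrix $\mu^{-1} Df$ has the same reduction as $\mu^{-1} A$, and this reduction is not nilpotent.
So $\|Df^m(z)\| = |\mu|^m$ along an orbit that stays in $N$.
At a generic point of $V$, the derivatives of the iterates are invertible and bounded.
Hence $f^n(V) \not\subset N$ for infinitely many $n$.

For large $j$, let $[a_j, b_j]$ be the largest interval of integers containing $n_j$ on which $f^n(V) \subset N$.
It is finite, and $a_j \to \infty$.
By $(*)$ we have $b_j - a_j \to \infty$, and {\it no subsequence of $(f^{a_j})$ or of $(f^{b_j})$ converges to $P$ uniformly on a ball}.

If $|\lambda| \ge 1$, then $\|f(z)\| \ge \|z\|$ on $N$.
This gives $\sup_V \|f^{a_j}\| \le \sup_V \|f^{n_j}\| \to 0$, a contradiction.
So $k = 2$ and $P$ is a saddle.

\step{3} Now $A(x, y) = (\lambda x, \mu y)$.
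Put $\theta = \max\{|\lambda|, |\mu|^{-1}\} < 1$, and take $r$ so small that $\|f(z) - Az\| \le \theta \|z\|$ on $N$.
Three consecutive points $z_-$, $z = (x, y)$, $z_+$ of an orbit in $N$ satisfy
$$
|x| \le \theta \|z_-\| \quad \mbox{and} \quad |y| \le \theta \max\{\|z_+\|, \theta \|z\|\}.
$$
Hence $\|z\| \le \theta \max\{\|z_-\|, \|z_+\|\}$, and so
$$
\sup_V \|f^n\| \le r \, \theta^{\min\{n - a_j, \, b_j - n\}} \quad \mbox{for } a_j \le n \le b_j.
$$
If $\Omega \subset F(f)$, let $h^s$ and $h^u$ be accumulation points of $(f^{a_j})$ and $(f^{b_j})$.
They are different from $P$, and the last estimate gives $h^s_n \to P$ and $h^u_{-n} \to P$.
They are not constant, because constant limit maps are fixed points.

\subsection{Polynomial maps.}
To finish the proof of Proposition~\ref{constant}, suppose by contradiction that $M = \Aff^2$ and that $P = 0$ is a saddle.

\step{1} There is an entire map $\psi : \Aff^1 \to \Aff^2$ with $\psi(0) = 0$, $\psi'(0) = (0, 1)$ and $f(\psi(t)) = \psi(\mu t)$.
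Indeed, after a homothety the nonlinear terms of $f$ have integral coefficients.
As $\|(\mu^n - A)^{-1}\| \le 1$ for $n \ge 2$, the formal solution has integral coefficients too.
It converges near $0$, and the functional equation extends it to $\Aff^1$.

If $r$ is small, the change of coordinates $(x, y) \mapsto \psi(y) + (x, 0)$ is an isometry of $N$.
In the new coordinates,
$$
f(x, y) = (x \, a(x, y), \ \mu y + x \, b(x, y)),
$$
with $|a| \le \theta$ and $|b| \le 1$ on $N$.

\step{2} Let $B \subset \Omega$ be a ball.
In Section~\ref{times}, take for $V$ a {\it connected} compact set containing $B \cup f(B)$.
Write $f^{b_j} = (x_j, y_j)$ on $V$, in the new coordinates.
Then $\sup_V |x_j| \le r \theta^{b_j - a_j} \to 0$.
No subsequence of $(f^{b_j})$ tends to $P$ on $B$.
So for large $j$ there is a classical point $w_j \in B$ with $|y_j(w_j)| \ge c$, where $c > 0$ is independent of $j$.
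Since $f^{b_j}$ commutes with $f$, for large $j$ we have
$$
|y_j(f(w_j))| = |\mu| \, |y_j(w_j)|.
$$
The connected subset $y_j(V)$ of the Berkovich line therefore contains the Gauss point of the disc $\{|t| \le |y_j(w_j)|\}$.
Let $\xi_j \in V$ be a preimage of this point.

Return to the affine coordinates and fix $m \ge 0$.
The norm of $f^{m + b_j}(\xi_j) - \psi(\mu^m y_j(\xi_j))$ tends to zero as $j \to \infty$.
On the other hand, the norm of $\psi(\mu^m y_j(\xi_j))$ is at least the supremum of $\|\psi\|$ on $\{|t| \le c |\mu|^m\}$.
So this supremum is at most $\sup_n \sup_V \|f^n\| < \infty$, for every $m$.
By Liouville's theorem $\psi$ is constant, a contradiction.
\qed

\section{Periodic components of the Fatou set.}
We now deduce Theorems~A and~C.
For H\'enon maps we need the following proposition.
Together with the Corank One Property, it also gives the classification of the periodic components of $F_b(f)$ for $k = 1$.
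The approximation by maps with algebraic coefficients used in its proof goes back to \cite{these}.

\begin{proposition}\label{automatic}
Suppose that $k = 1$, or that $f$ is a H\'enon map.
Then every periodic component of $F_b(f)$ is contained in $F(f)$.
\end{proposition}
\begin{proof}
As $F_b(f) \subset F_b(f^n)$ and $F(f^n) = F(f)$, it is enough to consider an invariant component $\Omega$.
Let $B \subset \Omega$ be a ball that each iterate sends into a ball of radius $r_0$.
Let $\eta$ be its Gauss point, $B' \subset B$ a strictly smaller ball, and $y \in B'$ a classical point.

\step{1} Suppose that $Df^{n_j}(\eta) \to 0$ for some sequence $n_j \to \infty$.
Then $Df^{n_j} \to 0$ uniformly on $B$.
The characteristic being zero, the diameter of $f^{n_j}(B')$ tends to zero.
Put $w_j = f^{n_j}(y)$.
By Lemma~\ref{vitali}, $\Delta(f^{n_j}, w_j) \to 0$ locally uniformly on $\Omega$.
Evaluating at $f(y)$ gives $\Delta(f(w_j), w_j) \to 0$.

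It follows that $(w_j)$ has a convergent subsequence.
For $k = 1$, this is because the non-zero form defining the fixed points tends to zero along $(w_j)$.
A H\'enon map has finitely many fixed points \cite{FM}.
So the ideal generated by the components of $f - \id$ contains a non-zero polynomial in each coordinate alone, and these polynomials tend to zero along the bounded sequence $(w_j)$.

By Proposition~\ref{constant}, the iterates converge on $\Omega$ to an attracting fixed point.
So $\Omega \subset F(f)$.

\step{2} Otherwise $\|Df^n(\eta)\|$ is bounded above and below.
Then $\|Df^m(f^n(\eta))\| \le C$ for all $m$ and $n$.
For $k = 1$ this is the chain rule.
For a H\'enon map, $J$ is a constant, which is at most $1$ since $J_n(\eta)$ is bounded, and we apply part 1 of Lemma~\ref{triangular} to $g_n = f^n$.
By the maximum principle, the same bound holds at every point of $B$.

Given a small $\e > 0$, let $g$ be a map with algebraic coefficients that is within $\e$ of $f$ (on a large polydisc, in the affine case).
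Lemma~\ref{shadow} gives $\Delta_B(g^n, f^n) \le C\e$ for all $n$.
The maps $g^n$ are bounded on $B$ and defined over a locally compact field, so they form a totally bounded set for $\Delta_{B'}$.
As $\e$ is arbitrary, so do the maps $f^n$.
By Proposition~\ref{fatou} we get $\Omega \subset F(f)$.
\end{proof}

\subsection{Proof of Theorem~A}
The four cases exclude each other.
If $\Gamma$ has a non-empty closed forward invariant subset containing no constant map, the Corank One Property shows that we are in case 2 or 3.

Suppose then that every such subset contains a constant map.
This applies to $\Gamma$ itself, and to the sets of accumulation points of $(h_n)$ as $n \to +\infty$ and as $n \to -\infty$.
If some constant limit map is an attracting point, we are in case 1 by Proposition~\ref{constant}.
Otherwise the same proposition shows that all the constant limit maps are saddles, and that (c) holds.
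An endomorphism of degree at least two has finitely many fixed points, so (a) and (b) hold too.
Finally, by (c) the orbit of a constant limit map is not dense in $\Gamma$.
By Lemma~\ref{recurrent}, $\Omega$ is not recurrent.
\qed

\subsection{Proof of Theorem~C}
For (i) the preceding proof applies, and Proposition~\ref{constant} excludes saddles.

For (ii), suppose that $\Omega$ is oscillating, and let $P \in \Sigma$.
Let $H$ be the line at infinity.
For large $R$ the set $W = H \cup \{\|z\| > R\}$ is forward invariant, and its iterates converge uniformly to $H$.
If $P \notin H$, then $\Omega$ is disjoint from $W$.
So $\Omega$ is a component of the set $F_b$ of the polynomial map, and this contradicts Proposition~\ref{constant}.
If $P \in H$, all the limit maps take their values in $H$.
The eigenvalue at $P$ normal to $H$ is zero, so $P$ is repelling for $f|_H$.
Then $h^s_n \to P$ forces $h^s_n = P$ for large $n$.
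By Lemma~\ref{shift} we get $h^s = P$, a contradiction.

For (iii), take $R$ so large that each factor of $f$ sends $\{|y| \ge |x|, \ |y| > R\}$ into itself and at least doubles $|y|$ there.
Under the successive factors, a bounded orbit avoids this set.
So the orbit of such a point $z$ is bounded by $\max\{R, \|z\|\}$.
Hence the interior of the set of points with bounded forward orbit is $F_b(f)$.
We conclude by Proposition~\ref{automatic} and (i).
\qed

\section{Oscillating components.}
Fix $k \ge 2$ and $d \ge 3$.
In this section we prove Theorem~B.
The map has a cycle of three saddles joined by invariant lines, like the real flow of May and Leonard \cite{ML}.
We shall find a connected invariant open set that spirals towards this cycle.

Write $[x : y : z : t_1 : \cdots : t_{k - 2}]$ for the coordinates of $\PP^k$, and put
\begin{align*}
\ell & = x + y + z, \\
A(x, y, z) & = p (x + y)(x + py) + z \big( (1 + p) x + 2 p y + z \big), \\
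Q & = p (x^2 + y^2 + z^2) + (1 + p^2)(xy + yz + zx).
\end{align*}
Define $f$ by
\begin{align*}
x' & = x \, \ell^{d - 3} A(x, y, z) + p^{2d} x^d, &
y' & = y \, \ell^{d - 3} A(y, z, x) + p^{2d} y^d, \\
z' & = z \, \ell^{d - 3} A(z, x, y) + p^{2d} z^d, &
t_i' & = t_i \, \ell^{d - 3} Q + p^{2d} t_i^d.
\end{align*}
The coefficients of $\ell^{d - 3} A$ are non-negative integers, with sum $3^{d - 3}(2p^2 + 5p + 2) < p^{2d}$.
Looking at the coordinate of largest complex modulus, we see that $x' = y' = z' = 0$ implies $x = y = z = 0$ over $\C$.
So $f$ is an endomorphism of $\PP^k$ defined over $\Q$.

\subsection{The plane.}
Suppose first that $k = 2$.
Then $f$ commutes with $\sigma[x : y : z] = [y : z : x]$.
We write $a \equiv_i b$ if $|a / b - 1| < |p|^i$, and we put
$$
\cL = \{u \in \Aff^1 - \{0\} \mid |1 + p^j u| > |p| \mbox{ for all } j \in \Z\}.
$$
If $u \in \cL$, then $|1 + p^j u| > |p| \max\{1, |p^j u|\}$ for all $j$.
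Moreover every $u' \equiv_1 p^j u$ belongs to $\cL$.

Consider the rational functions
$$
u = \frac{y}{x} \quad \mbox{and} \quad I = \frac{xyz}{(x + y)^2 (x + py)}.
$$
For each integer $m \ge 13$, define
\begin{align*}
U_m & = \{u \in \cL, \ |p|^{m - 6} < |u| < |p|^{5 - m}, \ I \equiv_1 p^m\}, \\
E_m & = U_m \cap \{|u| \ge |p|^{6 - m}\}.
\end{align*}
We have $z / x = I (1 + u)^2 (1 + pu) / u$.
So $(u, I)$ identifies $U_m$ with the product of an open annulus deprived of finitely many closed discs, and of an open disc.
Thus $U_m$ is open and connected, and $E_m$ is not empty.
The same formula shows that on $U_m$,
\begin{equation}\label{thin}
\frac{|z|}{\max\{|x|, |y|\}} \le |p|^m \max\{|u|^{-1}, 1, |pu|\} < |p|^6.
\end{equation}

\begin{lemma}\label{spiral}
On $U_m$ we have $u \circ f \equiv_2 u / p$ and $I \circ f \equiv_1 I$.
Moreover
$$
f(U_m - E_m) \subset U_m \quad \mbox{and} \quad \sigma(E_m) \subset U_{m + 1} - E_{m + 1}.
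$$
\end{lemma}
\begin{proof}
\step{1} Normalize $\max\{|x|, |y|\} = 1$.
Then $|z| < |p|^6$ and $|\ell| = |x + y| > |p|$, while $|x + py|$ and $|px + y|$ are larger than $|p|^2$.
For $z = 0$, the forms $A(x, y, z)$, $A(y, z, x)$, $A(z, x, y)$ and $Q$ are equal to
\begin{gather*}
p (x + y)(x + py), \qquad (x + y)(x + py), \\
(px + y)^2 \quad \mbox{and} \quad (x + py)(px + y),
\end{gather*}
respectively.
Each of these has absolute value larger than $|p|^4$.
Since $2d \ge (d - 3) + 6$, we obtain
\begin{align*}
x' & \equiv_2 \ell^{d - 3} \, p x (x + y)(x + py), \\
y' & \equiv_2 \ell^{d - 3} \, y (x + y)(x + py), \\
z' & \equiv_2 \ell^{d - 3} \, z (px + y)^2.
\end{align*}
Thus $u' = y' / x' \equiv_2 u / p$.
As $u \in \cL$, it follows that $1 + u' \equiv_1 1 + u / p$ and $1 + pu' \equiv_1 1 + u$.
Therefore
\begin{align*}
x' + y' & \equiv_1 \ell^{d - 3} (x + y)(x + py)(px + y), \\
x' + py' & \equiv_1 \ell^{d - 3} \, p (x + y)^2 (x + py).
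\end{align*}
Substituting in the definition of $I$ gives $I \circ f \equiv_1 I$.
The inclusion $f(U_m - E_m) \subset U_m$ follows.
For later use, note that $|z'| < |p|^3 |x' + y'|$, so that
\begin{equation}\label{sum}
x' + y' + z' \equiv_1 \ell^{d - 2} Q.
\end{equation}

\step{2} On $E_m$ we have $|x / y| \le |p|^7$ and $|z / y| < |p|^6$.
Hence
$$
I \circ \sigma \equiv_1 \frac{xz}{y^2} \equiv_1 pI \equiv_1 p^{m + 1}
\quad \mbox{and} \quad
u \circ \sigma = u \, \frac{xz}{y^2} \equiv_1 p^{m + 1} u.
$$
So $u \circ \sigma \in \cL$ and $|p|^7 \le |u \circ \sigma| < |p|^6$.
As $m \ge 13$, this gives $\sigma(E_m) \subset U_{m + 1} - E_{m + 1}$.
\end{proof}

By the lemma, the open set
$$
U = \bigcup_{m \ge 13} \sigma^{-m}(U_m)
$$
satisfies $f(U) \subset U$.
It is connected, because consecutive terms of the union meet.
On $U$ we have $|\ell| > |p| \, \|(x, y, z)\|$.

\subsection{Proof of Theorem~B}
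Let $k \ge 2$ be arbitrary, put $s_i = t_i / \ell$, and let
$$
U' = \{[x : y : z] \in U, \ |s_i| < 1 \mbox{ for all } i\}.
$$
This is a connected open set, contained in a polydisc of the chart $\{\ell \neq 0\}$.
By symmetry, (\ref{sum}) holds on all of $U$.
So $f$ acts on the $s_i$ by
$$
s_i' = \alpha s_i + \beta s_i^d,
$$
where $\alpha$ and $\beta$ are functions on $U$ with $|\alpha| = 1$ and $|\beta| < 1$.
Hence $f(U') \subset U'$.
By Proposition~\ref{fatou}, $U'$ is contained in an invariant component $\Omega$ of $F_b(f) = F(f)$.

On $U'$, the minor of $Df^n$ corresponding to the variables $s_i$ has absolute value $1$.
So every limit map has rank at least $k - 2$.

Let $B \subset U'$ be a ball lying over $\sigma^{-13}(U_{13})$.
The function $u \circ \sigma^{13}$ does not vanish on $B$, so its absolute value is constant there.
By Lemma~\ref{spiral}, the iterates of $B$ lie successively over $\sigma^{-m}(U_m)$, for $m = 13, 14, \ldots$
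For $m \ge 14$, during the $m$-th passage $|u \circ \sigma^m|$ is constant on each iterate of $B$.
It starts below $|p|^6$, and it is multiplied by $p$ at each step until it reaches $p^{m - 6}$.

During this passage $|xyz| \le |p|^m \|(x, y, z)\|^3$.
So every limit map sends $B$, and hence $\Omega$, into $\{xyz = 0\}$.
At some time of the passage we have $p^{m/2} \le |u \circ \sigma^m| < p^{m/2 + 1}$.
By (\ref{thin}), the point $[x : y : z]$ is then within $p^{-m/2}$ of the vertex $\sigma^{-m}[0 : 1 : 0]$.
Let $m \to \infty$ in each class modulo $3$.
We get three limit maps, with values in the subspaces
$$
\{x = y = 0\}, \quad \{y = z = 0\} \quad \mbox{and} \quad \{z = x = 0\}.
$$

These subspaces are invariant under $f$.
If $\Omega$ were recurrent, Lemma~\ref{recurrent} would imply that every limit map takes its values in all three of them.
This is impossible, since limit maps send $U'$ into a polydisc on which $\ell \neq 0$.
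So $\Omega$ is not recurrent.
For $k = 2$ the three subspaces are the vertices of the triangle, and $\Omega$ is oscillating by Theorem~A.
\qed

\section{Appendix.}
We prove here the compactness statement on which Proposition~\ref{fatou} and Lemma~\ref{vitali} are based.
For an affinoid $V$ we write $\|\cdot\|_V$ for the supremum norm on its algebra $\cO(V)$.
If $V$ is defined over a field $K$, we write $\cO_K(V)$ for the algebra of the functions defined over $K$.

\begin{lemma}\label{restriction}
Every point $\xi \in M$ has arbitrarily small affinoid neighborhoods $V \subset V'$ with the following properties.
\begin{enumerate}
\item For every large enough finite extension $K$ of $\Q_p$, the affinoids $V$ and $V'$ are defined over $K$, and bounded subsets of $\cO_K(V')$ are relatively compact in $\cO_K(V)$.
\item For every ball $B \subset V$ and every $\e > 0$ there is $C > 0$ such that
$$
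\|\phi\|_V \le \max\{\e \|\phi\|_{V'}, \ C \|\phi\|_B\} \quad \mbox{for all } \phi \in \cO(V').
$$
\end{enumerate}
\end{lemma}
\begin{proof}
\step{1} In an affine chart, $\xi$ has arbitrarily small neighborhoods of the form $V' = \{|P_i| \le 1, \ |Q_j| \ge 1\}$, with $|P_i(\xi)| < 1 < |Q_j(\xi)|$.
Here the $P_i$ and $Q_j$ are finitely many polynomials, and the $P_i$ include a non-zero multiple of each coordinate.
By density we can take their coefficients algebraic over $\Q_p$.
For $\theta \in |\C_p^*|$ smaller than and close to $1$, let $V$ be the connected component of $\{|P_i| \le \theta, \ |Q_j| \ge \theta^{-1}\}$ containing $\xi$.
It is a neighborhood of $\xi$, defined over a finite extension $K$.

The elements of a bounded subset of $\cO_K(V')$ are power series in the $P_i$ and $Q_j^{-1}$, with uniformly bounded coefficients in $K$.
On $V$ these variables have absolute value at most $\theta$.
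As $K$ is locally compact, 1 follows.

\step{2} Enlarge $K$ so that $B$ is defined over it.
We first prove the inequality for $\phi \in \cO_K(V')$.
If it fails for every $C$, there is a bounded sequence $(\phi_n)$ in $\cO_K(V')$ with $|p| < \|\phi_n\|_V \le 1$ and $\|\phi_n\|_B \to 0$.
By 1, a subsequence converges on $V$ to a non-zero function that vanishes on $B$.
This is impossible, since $V$ is connected and regular.

As a Banach space over $K$, the field $\C_p$ is isomorphic to the space of null sequences.
Let $(e_i)$ be the corresponding basis.
For $W = V'$, $V$ or $B$, every $\phi \in \cO(W) = \cO_K(W) \widehat\otimes_K \C_p$ is uniquely a sum $\sum e_i \phi_i$ with $\phi_i \in \cO_K(W)$.
This decomposition commutes with restriction.
Moreover $\|\phi\|_W$ and $\max_i \|\phi_i\|_W$ are comparable, because the supremum norm of a reduced affinoid algebra is equivalent to its Banach norm.
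Applying the inequality to each $\phi_i$ gives it for $\phi$, up to a factor independent of $\e$.
This proves 2.
\end{proof}

\begin{thebibliography}{Ber93}

\bibitem[ADP]{ADP} K.~Allen, D.~DeMark, C.~Petsche. {\it Non-Archimedean H\'enon maps, attractors, and horseshoes.} arXiv:1610.04271.

\bibitem[BS]{BS} E.~Bedford, J.~Smillie. {\it Polynomial diffeomorphisms of $\C^2$. II. Stable manifolds and recurrence.} J. Amer. Math. Soc. {\bf 4} (1991).

\bibitem[Be00]{Be00} R.~Benedetto. {\it $p$-adic dynamics and Sullivan's no wandering domains theorem.} Compositio Math. {\bf 122} (2000).

\bibitem[Be19]{Be19} R.~Benedetto. {\it Dynamics in one non-archimedean variable.} Graduate Studies in Mathematics 198, Amer. Math. Soc., 2019.

\bibitem[Ber90]{Ber90} V.~Berkovich. {\it Spectral theory and analytic geometry over non-Archimedean fields.} Math. Surveys and Monographs 33, Amer. Math. Soc., 1990.

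\bibitem[Ber93]{Ber93} V.~Berkovich. {\it \'Etale cohomology for non-Archimedean analytic spaces.} Publ. Math. IH\'ES {\bf 78} (1993).

\bibitem[Bi]{Bi} R.~Birkett. {\it Skew products on the Berkovich projective line.} arXiv:2310.17628.

\bibitem[FKT]{FKT} C.~Favre, J.~Kiwi, E.~Trucco. {\it A non-archimedean Montel's theorem.} Compositio Math. {\bf 148} (2012).

\bibitem[FS]{FS} J.~E.~Forn{\ae}ss, N.~Sibony. {\it Classification of recurrent domains for some holomorphic maps.} Math. Ann. {\bf 301} (1995).

\bibitem[FW]{FW} H.~I.~Freedman, P.~Waltman. {\it Persistence in models of three interacting predator-prey populations.} Math. Biosci. {\bf 68} (1984).

\bibitem[FM]{FM} S.~Friedland, J.~Milnor. {\it Dynamical properties of plane polynomial automorphisms.} Ergodic Theory Dynam. Systems {\bf 9} (1989).

\bibitem[KS]{KS} S.~Kawaguchi, J.~H.~Silverman. {\it Nonarchimedean Green functions and dynamics on projective space.} Math. Z. {\bf 262} (2009).

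\bibitem[LP]{LP} M.~Lyubich, H.~Peters. {\it Classification of invariant Fatou components for dissipative H\'enon maps.} Geom. Funct. Anal. {\bf 24} (2014).

\bibitem[ML]{ML} R.~May, W.~Leonard. {\it Nonlinear aspects of competition between three species.} SIAM J. Appl. Math. {\bf 29} (1975).

\bibitem[NZ]{NZ} H.~Nie, S.~Zhao. {\it Berkovich dynamics of twisted rational maps.} arXiv:2311.02498.

\bibitem[RL03]{these} J.~Rivera-Letelier. {\it Dynamique des fonctions rationnelles sur des corps locaux.} Ast\'erisque {\bf 287} (2003).

\bibitem[RL04]{RL} J.~Rivera-Letelier. {\it Sur la structure des ensembles de Fatou $p$-adiques.} arXiv:math/0412180.

\bibitem[RV]{RV} R.~Rodr\'{\i}guez V\'azquez. {\it Non-Archimedean normal families.} arXiv:1607.05976.

\bibitem[Sc]{Sc} A.~J.~Schwartz. {\it A generalization of a Poincar\'e--Bendixson theorem to closed two-dimensional manifolds.} Amer. J. Math. {\bf 85} (1963).

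\bibitem[Ue]{Ue} T.~Ueda. {\it Holomorphic maps on projective spaces and continuations of Fatou maps.} Michigan Math. J. {\bf 56} (2008).

\end{thebibliography}

\end{document}
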